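# Pathwidth in time $2^{O(k^{5/3}\log k)}\,n$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Bodlaender, Jaffke and Telle [1] proved the Merge Dominator Lemma to attack a bottleneck in the typical-sequence algorithms for pathwidth and treewidth. The lemma does not make those algorithms asymptotically faster. They restate the long-standing question of whether pathwidth at most $k$ can be decided in time $2^{o(k^2)}n^{O(1)}$. We show that it can.

**Previous results.** These are the best bounds I know.

- For pathwidth, typical sequences [2,3] give time $2^{O(k^2)}n$; see Fürer [4]. This bound is still the one used in 2026 [5].
- Korhonen and Lokshtanov [6] improved treewidth to $2^{O(k^2)}n^4$. Their result does not improve pathwidth.
- Cutwidth at most $k$ can be decided in time $2^{O(k^2)}n$ [7].
- Excluded minors for pathwidth at most $k$ have size $2^{O(k^4)}$ [8].

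**New results.** Let $k\ge2$.

**Theorem A.** A deterministic algorithm decides whether an $n$-vertex graph has pathwidth at most $k$ in time $2^{O(k^{5/3}\log k)}n$. A decomposition, if one exists, can be found in time $2^{O(k^{5/3}\log k)}n^{O(1)}$.

**Corollary B.** The same bounds hold for the cutwidth of undirected graphs.

**Theorem C.** Every minor-minimal graph of pathwidth greater than $k$ has $2^{O(k\log k)}$ vertices.

**Method.** Typical-sequence algorithms tabulate $2^{O(k^2)}$ possible behaviours of each subgraph. We instead count the separators at which an optimal decomposition needs to *pause* inside a subgraph. Over all possible surroundings, only $k^{O(d^3)}$ separators of size $d$ are needed (Section 4). After reducing the graph to $k^{O(k)}$ vertices, we describe every bag by $O(k^{2/3})$ locations and by such separators of size about $k^{1/3}$.

Uncrossing at a minimum underlies the Split Lemma of [1], the commitment arguments of Tamaki [9] and Nagamochi [10], and the dominant schedules of Jin et al. [11]. Contracting along disjoint paths follows [8,12]. Besides Menger's theorem and the Erdős–Szekeres theorem, we use two results.

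- **Sunflower lemma [13].** More than $d!(p-1)^d$ distinct $d$-sets include $p$ sets whose pairwise intersections all equal one core. They can be found in polynomial time.
- **Korhonen [14].** In time $2^{O(k)}n$ one can find a tree decomposition of width at most $2k+1$ or conclude that the treewidth exceeds $k$.

## 2. States and strips

From now on $k$ bounds the *bag size*, so we test for pathwidth at most $k-1$.

A **state** of $G$ is a map $x:V(G)\to\{0,1,2\}$ in which no edge joins a $0$ to a $2$. The values are called *untouched*, *open* and *closed*. *Touched* means open or closed. Let $f(x)$ be the number of open vertices. States form a lattice under coordinatewise minimum and maximum, and
$$f(x\wedge y)+f(x\vee y)=f(x)+f(y).\tag{1}$$
Hence $f$ has a least minimizer on every interval $[x,y]$. It is computable by a minimum cut.

A **chain** is a sequence of states in which each step raises one coordinate by one. Its width is the maximum of $f$. Meeting or joining a chain with a fixed state gives a chain, once repetitions are dropped. Chains can be reversed using $x\mapsto2-x$.

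A connected set with no open vertex is entirely untouched or entirely closed. So the times at which a connected set has an open vertex form an interval, its *lifetime*.

For disjoint $L,R\subseteq D$, let $w(D;L,R)$ be the least width of a chain of $G[D]$ from "$L$ open, the rest untouched" to "$R$ open, the rest closed". It is symmetric in $L$ and $R$. The number $w(D)=w(D;\emptyset,\emptyset)$ is the pathwidth of $G[D]$ plus one. Write $\hat w=\min(w,k+1)$.

Call $G$ **tame** if $G-H$ has at most $k^{O(1)}(|H|+1)$ components for every vertex set $H$. Call $D$ **compact** if $N(D\setminus Q)\subseteq Q$ for some $Q$ of size $O(k)$. All implicit constants are absolute. A compact set in a tame graph induces a tame graph, because a component of $G[D]-H$ avoiding $Q$ is a component of $G-(H\cup Q)$.

A **strip** of thickness $\lambda\ge1$ consists of connected *blocks* $B_1,\dots,B_m$, disjoint $\lambda$-sets $L_0,\dots,L_m$, and a set of *apex* vertices outside the blocks, such that:

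- $B_i\cap B_{i+1}=L_i$, and nonconsecutive blocks are disjoint;
- $B_i$ contains $\lambda$ disjoint $L_{i-1}$–$L_i$ paths;
- every edge meeting $\bigcup B_i\setminus(L_0\cup L_m)$ lies within a block or ends at an apex.

Put $h(B_i)=w(B_i;L_{i-1},L_i)$. On a union of consecutive blocks other than $B_1$ and $B_m$, let $E_i$ be the state with $L_i$ open, everything earlier closed, and everything later untouched. The disjoint paths show that
$$\text{every state between two of the }E_i\text{ has at least }\lambda\text{ open vertices.}\tag{2}$$

**Lemma 1.** Suppose a chain of width at most $k$ takes all blocks of a strip from untouched to closed. Select $8k+2$ blocks. Then there are selected, pairwise nonconsecutive indices $a<c<b$ and a state $P$ of the chain such that:

- one of $B_a,B_b$ is closed in $P$ and the other is untouched;
- $P$ has at least $h(B_c)$ open vertices in $M=B_{a+1}\cup\dots\cup B_{b-1}$.

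*Proof.* Take $4k+1$ disjoint selected blocks. At most $k$ of their lifetimes share a point, so five lifetimes are pairwise disjoint. By Erdős–Szekeres, three occur in monotone order. By symmetry, say the order is $B_a,B_c,B_b$.

Consider the chain on $M$ from the closing of $B_a$ to the closing of $B_c$. The map $P\mapsto(P\vee E_{c-1})\wedge E_c$ turns it into a chain from $E_{c-1}$ to $E_c$. By (1) and (2), this map does not increase $f$. ∎

**Lemma 2.** Let $K$ be tame, $2\le m\le k^{O(1)}$ and $d\le4k$. Let $x_0\le\dots\le x_p$ be states of $K$ with $f\le d$, each touching a vertex that its predecessor does not. For a large enough constant $c$:

**(a)** If $p\ge\Lambda k^{cd}$ with $\Lambda\ge1$, we can find in polynomial time a strip with $m$ blocks and thickness at most $d$. Its apex set is open in two of the $x_j$. For each $i$, some $\Lambda$ consecutive states $x_j$ touch all of $L_{i-1}$ and close nothing in $L_i$.

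**(b)** If $p\ge k^{ck}$ and we can compute $\hat w$ on compact sets, we can find a set with $w>k$, or such a strip with two more properties. Every apex has a neighbour in every block, and every block has the same value of $w$ as the union of all blocks.

*Proof.* Let $S_i$ be the open set of $x_i$. Mark one newly touched vertex at each index. A *window* $(C,a,b)$ is a component $C$ of the subgraph induced by $\{v:x_a(v)<x_b(v)\}$. This set is compact, so it has $k^{O(1)}$ components, each compact. The *weight* of the window is the number of its marks with index in $(a,b]$. Define:

- $\mu=\max_{a\le i\le b}|S_i\cap C|$;
- $\lambda$, the maximum number of disjoint $S_a$–$S_b$ paths in $C$;
- $\eta$, the number of vertices of $S_a\cap S_b$ adjacent to $C$.

Let $(C',a',b')$ be a window with $C'\subseteq C$ and $[a',b']\subseteq[a,b]$. Each of the $\lambda$ paths contains a vertex of $S_{a'}\cap S_{b'}$, or an $S_{a'}$–$S_{b'}$ subpath inside a window for $[a',b']$. Suppose $\nu$ paths have no such subpath in $C'$. Each of them has an open vertex outside $C'$ throughout $[a',b']$. Thus $\mu'\le\mu-\nu$ and $\lambda'\ge\lambda-\nu$.

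Similarly, if $g=|C\cap S_{a'}\cap S_{b'}|$, then $\mu'\le\mu-g$ and $\eta'\le\eta+g$. So none of the nonnegative integers
$$\mu,\qquad\mu-\lambda,\qquad\mu+\eta,\qquad w(C)$$
increases. Track the first two for (a), and all four for (b).

Start with a heaviest window for $[0,p]$. Split its interval into parts numbered $0,\dots,2m$ of nearly equal weight, and take a heaviest subwindow in each. If a tracked number drops in one of them, continue with that subwindow. Each round divides the weight by $k^{O(1)}$. There are $O(d)$ rounds in (a) and $O(k)$ in (b).

When nothing drops, every part has $\nu=g=0$ and $\lambda'=\lambda$. Moreover, no other subwindow of that part contains an $S_{a'}$–$S_{b'}$ path, since that would force $\mu'<\mu$. By Menger's theorem, $K[C]$ has a state $z_i$ with exactly $\lambda$ open vertices between the end states of part $2i$. The state $z_1$ has touched and untouched vertices, so $\lambda\ge1$.

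Let $L_i$ be the open set of $z_i$, and put
$$B_i=\{v\in C:z_{i-1}(v)\le1\le z_i(v)\}.$$
The apices are the $\eta$ vertices above. The $L_i$ are disjoint because $g=0$. The intersection and edge conditions hold because the $z_i$ are nested states. Each of the $\lambda$ paths meets each $L_i$ exactly once, which gives the path condition.

Block $B_i$ contains the chosen subwindow of part $2i-1$, and this subwindow meets all $\lambda$ paths. Since $C$ is connected, every component of $B_i$ meets $L_{i-1}\cup L_i$. Hence $B_i$ is connected. The interval of that part supplies the $\Lambda$ states. Equality of the last two tracked numbers gives (b). ∎

## 3. Runs and witnesses

Let $V(G)=\{v_1,\dots,v_n\}$, $\Gamma\subseteq V(G)$ and $T=N(\Gamma)$. A **configuration** of $\Gamma$ is a map $\Gamma\cup T\to\{0,1,2\}$ in which no edge meeting $\Gamma$ joins a $0$ to a $2$. For configurations, $f$ and "open set" refer to $\Gamma$ only.

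An **environment** is a finite sequence of pairs $(\sigma_i,b_i)$. Here $\sigma_0\le\sigma_1\le\cdots$ are maps $T\to\{0,1,2\}$, and the $b_i\le k$ are integer capacities. A **position** is a pair $(X,i)$, where $X$ is a configuration with $X|_T=\sigma_i$. Positions form a lattice, and $F(X,i)=f(X)-b_i$ satisfies (1). We use the same letter for a position and its configuration.

A **tail** is a sequence of positions with $F\le0$ that ends with $\Gamma$ closed and $i$ maximal. Each step raises one vertex of $\Gamma$ by one, or raises $i$ by one. A step of the second kind is a **tick**. A **run** is a tail that starts with $\Gamma$ untouched and $i=0$.

Break ties using
$$\tilde f(X)=f(X)+\sum_{v_j\in\Gamma}3^{-j}X(v_j),$$
which determines $X|_\Gamma$. A run is *no worse* than another in the same environment if its $\tilde f$ is no larger at each tick. A run is **minimal** if every run no worse than it has the same values at all ticks. A subset of $\Gamma$ is **stable for $\Gamma$** if it is empty or is the open set at a tick of a minimal run in some environment.

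**Lemma 3.** Let $\mathcal L$ be a laminar family of subsets of $\Omega$, containing $\Omega$, whose disjoint members are nonadjacent. Every run on $\Omega$ can be replaced by one that is no worse and has this property: at each step that changes no vertex of $\Gamma\in\mathcal L$, the open set in $\Gamma$ is stable for $\Gamma$.

*Proof.* Use induction on $|\mathcal L|$. First pass to a minimal run $P_0,P_1,\dots$. Call the maximal proper members of $\mathcal L$ *children*. Give each child $\Gamma$ the environment
$$\sigma_j=P_j|_{N(\Gamma)},\qquad b_j=\max\{f(P_{j-1}|_\Gamma),f(P_j|_\Gamma)\},$$
where $P_{-1}=P_0$. The original run induces a run on $\Gamma$ whose $j$th tick occurs at $P_{j-1}|_\Gamma$. Replace it using induction.

Recombine in rounds. In round $j$, first perform the original step $j$ if it belongs to no child. Then let the children, one after another, perform their steps of index $j$.

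Each child respects its capacity $b_j$ throughout the round. At most one child changed in the original step $j$, so the capacity for $\Omega$ is respected. Each idle child is at a tick of its own run, or at its start or end, so induction gives stability inside it. Finally, $\tilde f$ is additive. The new run is therefore no worse than a minimal run, and is itself minimal. ∎

For a tail starting at $X$, let $U_\rho$ be its first position such that the lattice interval $[X,U_\rho]$ contains a position with $F\le-\rho$. It exists exactly for $0\le\rho\le\rho^*$, for some $\rho^*\le k$, and $U_0=X$.

Assume now that $|T|\le9k$. A **patch** is a connected set $D\subseteq\Gamma$ with a map $y:D\to\{1,2\}$. With $R=y^{-1}(1)$, its *hubs* are the vertices of $N(D\setminus R)\setminus D$, and its *demand* is $\hat w(D;\emptyset,R)-|R|$. An indexed family of patches is **$a$-regular** if:

- each vertex lies in at most $a$ patches;
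- each patch has at most $10k$ hubs;
- each hub is a hub of at least $20k^2a$ patches.

A **weak witness** for a configuration $X$ is a sequence of configurations $X=Y_0\le\dots\le Y_{\rho^*}$ satisfying the conditions below. For $\rho^*<\rho\le k+1$ put $Y_\rho=\top$, a formal top element that touches everything. The first two conditions apply only to $\rho\le\rho^*$.

- **(W1)** $f(Y_\rho)+\rho\le k$. Every other $Y\in[X,Y_\rho]$ that agrees with $Y_\rho$ on $T$ has $f(Y)>f(Y_\rho)$.
- **(W2)** If a chain that is constant on $T$ and has width at most $f(Y_\rho)+\rho$ leads from $Z\ne Y_\rho$ to $Y_\rho$, then $f(Z)\ge f(Y_\rho)$.
- **(W3)** Take any $a$-regular family of patches of demand at least $\rho$, at most one of them entirely closed in $X$. Then $Y_\rho$ touches at most $30k^2a$ of them.
- **(W4)** Take any strip of $G$ with blocks in $\Gamma$ and at most $10k$ apices. Then $Y_\rho$ touches at most $400k^3$ blocks that are untouched by $X$ and have $h\ge\lambda+\rho$.

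The witness is **strong** if (W2) holds with $f(Z)>f(Y_\rho)$.

**Lemma 4.** The position $X$ just after a tick of a minimal run has a strong witness. In it, $Y_\rho$ is the least minimizer of $f$ among the configurations in $[X,U_\rho]$ having its values on $T$. The same holds for the reverse of a minimal run, with a weak witness.

*Proof.* A reversed minimal run is minimal for the opposite sign of the perturbation. Let $\tilde F$ be $F$ with the appropriate perturbation. The perturbation varies by less than one, so an inequality $\le$ for $\tilde F$ implies the same for $F$.

Write $U=U_\rho$. Let $\hat Y$ be the least minimizer of $\tilde F$ on $[X,U]$. Let $Y=Y_\rho\le\hat Y$ be the least minimizer of $F$ on $[X,U]$ having the same index as $\hat Y$. Applying (1) to the minimizers for two values of $\rho$ shows first that $\hat Y$, and then that $Y$, is nondecreasing in $\rho$. Property (W1) is immediate.

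*(W2).* Suppose $Z$ violates it. Give $Z$ the index of $Y$. Then $\tilde F(Z)<\tilde F(\hat Y)$. In the strong case this uses $Z<Y\le\hat Y$ and the positive perturbation.

As $P$ runs from $X$ to $U$, the positions $(P\wedge\hat Y)\vee Y$ lead from $Y$ to $\hat Y$, with $F\le0$ by (1). So a chain with $F\le0$ leads from $Z$ to $\hat Y$. Let $Z^+$ minimize $\tilde F$ on $[Z,\hat Y]$. Joining the chain with $Z^+$ gives such a chain from $Z^+$ to $\hat Y$. Form a new run from:

1. the positions $P\wedge Z^+$, for $P$ from the start to $U$;
2. the chain from $Z^+$ to $\hat Y$;
3. the positions $P\vee\hat Y$, for $P$ from $X$ to the end.

By (1), part 1 satisfies $\tilde F(P\wedge Z^+)\le\tilde F(P\wedge\hat Y)\le\tilde F(P)$, and part 3 satisfies $\tilde F(P\vee\hat Y)\le\tilde F(P)$. So the new run is no worse. Since $Z^+\le U$ and $\tilde F(Z^+)<\tilde F(\hat Y)$, we have $Z^+\not\ge X$. Thus the tick entering $X$ has changed, contradicting minimality.

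Properties (W3) and (W4) are immediate if $U=X$. Otherwise let $V$ be the position before $U$. If $\rho>\rho^*$, let $U=V$ be the last position. In both cases,
$$\text{no position in }[X,V]\text{ has }F\le-\rho.\tag{3}$$

*(W3).* Consider a patch $(D,y)$ that is untouched in $X$ and closed in $V$. The states $P|_D\wedge y$ form a chain from $0$ to $y$. So some $P$ between $X$ and $V$ touches $D$ and has $f(P|_D\wedge y)\ge f(y)+\rho$.

If all hubs were touched in $P$, raising $P$ to $P\vee y$ on $D$ would contradict (3), by (1). So some hub is first touched later. Just before that step, $D$ is touched but not entirely closed, and hence has an open vertex. Each hub accounts in this way for at most $ka$ patches.

Let $V$ touch $\tau$ patches. A closed hub forces all its patches to be touched, so $V$ closes at most $10k\tau/(20k^2a)$ hubs. At most $10k$ hubs are open in $V$. Also $X$ touches at most $ka+1$ patches, and at most $ka$ have an open vertex in $V$. Therefore
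$$\tau\le2ka+1+ka\Bigl(10k+\frac{\tau}{2ka}\Bigr).$$
Thus $U$ touches at most $\tau+a\le30k^2a$ patches.

*(W4).* Consider $X$, $V$, $U$, and the positions just before an apex changes. At most $2k(20k+3)$ blocks have an open vertex in one of these positions. Remove those blocks.

If (W4) fails, one remaining stretch of consecutive blocks contains $8k+2$ of the counted blocks. This stretch is connected, so it is untouched in $X$ and closed in $U$, hence also in $V$. No apex changes during its lifetime, so all apices adjacent to it are open then.

Take $P$, $M$ and $c$ from Lemma 1. Replace $P|_M$ by $E_c$ or $2-E_c$, according to the direction. The result is a position in $[X,V]$, and $f$ has dropped by at least $\rho$. This contradicts (3). ∎

An open set does not determine which of the remaining components are closed. The next lemma controls this. Consider a tail from $X$ with open set $S$. A component $D$ of $G[\Gamma\setminus S]$ is **loose** if all its neighbours are open in $X$. It is **free** if, in addition, $U_{w(D)}$ exists and closes none of its neighbours.

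**Lemma 5.** Parts (a) and (b) need no bound on $|T|$.

**(a)** Only $O(k^{3/2})$ untouched loose components are not free.

**(b)** If a closed component $D$ is free, then from an optimal chain of $G[D]$ we can compute a tail starting at $X$ with $D$ reset to untouched.

**(c)** If the tail follows a tick of a minimal run, no closed component is free.

*Proof.* (a) Suppose some loose components have a total of at least $\rho$ open vertices at a position $P$, and are all closed at a later position $V$. Closing them in $P$ shows that $U_\rho$ exists and $U_\rho\le V$.

Let $D$ be untouched, loose and not free, and put $\rho=w(D)$. By this observation, $U_\rho$ exists and is no later than the closing of $D$. It closes a neighbour of $D$, so it touches $D$. Hence $D$ has an open vertex at $U_\rho$, with at most one exception for each $\rho$.

Put $\ell=\lceil\sqrt k\rceil$. Let $\rho'$ be the least multiple of $\ell$ above $\rho$. Let $V$ precede $U_{\rho'}$, or be the last position if $U_{\rho'}$ does not exist. If $D$ is not closed in $V$, it has an open vertex in $V$ or in $U_{\rho'}$. This accounts for $O(k^2/\ell)$ components in total.

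Suppose $m$ components remain for a given $\rho$. Each has a peak with at least $\rho$ open vertices. At least half of the peaks lie weakly on one side of $U_\rho$. At the nearest of these, the components have at least $\rho+m/2-1$ open vertices together. The observation gives $\rho+m/2-1<\rho'$, so $m=O(\ell)$. Summing over $\rho\le k$ proves (a).

(b) Let $Y$ minimize $F$ on $[X,U_{w(D)}]$. Follow $P\wedge Y$ with $D$ untouched until reaching $Y$. Process $D$ there, and then follow $P\vee Y$.

(c) Otherwise, resetting $D$ in $Y_{w(D)}$ violates the strong form of (W2). ∎

## 4. There are few small stable sets

In this section $G$ is tame, $|T|\le9k$, and $1\le d\le t:=\lceil k^{1/3}\rceil$.

**Lemma 6.** Let $X_j$, $j\in J$, be configurations with $f\le d$ and weak witnesses. Suppose there are *markers* $s_j\in\Gamma$ such that $X_i$ touches $s_j$ exactly when $i=j$. Then $|J|\le k^{O(d^2)}$.

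*Proof.* Define the *excess*
$$e(Y)=f(Y)-\min\{f(Z):Z\le Y,\ Z|_T=Y|_T\}\ge0.$$
We proceed in stages. A stage has an index set $J$, of size $p$, and numbers $\rho,r$. For every $j\in J$, the witness entry $Y^j=Y^j_\rho$ is not $\top$, has excess at most $d$, and touches at most $r$ markers of $J$. Initially $\rho=0$ and $r=1$.

Suppose $p\ge rk^{cd}$ for a large constant $c$. We construct a next stage with $|J'|\ge p/(8k)$ and $r'\le rk^{O(d)}$, in which every excess has strictly decreased. This can happen at most $d$ times, which proves the lemma.

*Step 1: find a gap in the frequencies.* Let $o(v)$ and $c(v)$ count the $Y^j$ in which $v$ is open and closed, and let $u(v)=o(v)+c(v)$. Let $B$ be the join of $s=9k^2$ independent uniform samples from the $Y^j$.

At most $9k$ samples already attain the values of $B$ on $T$. Their join has $f\le s$. By (1), each further sample increases $f$ by at most its excess. Hence $f(B)\le s(d+1)$.

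If $u(v)\le p/(2s)$, then $v$ is open in $B$ with probability at least
$$s\,\frac{o(v)}p\Bigl(1-\frac{u(v)}p\Bigr)^{s-1}\ge\frac{s\,o(v)}{2p}.$$
So the sum of $o(v)$ over these $v\in\Gamma$ is at most $4dp$.

Let $q$ be a sufficiently large fixed power of $k$. The ranges $(16rq^i,16rq^{i+1}]$, for $0\le i<200d$, lie below $p/(2s)$. For one of them, $(a_0,qa_0]$, the vertices of $\Gamma$ with $u(v)$ in the range have $\sum o(v)\le p/50$.

For an integer $a\in[a_0,2a_0)$, call $v\in\Gamma$ *crossing* if $c(v)\le a<u(v)$. A crossing vertex is *light* if $u(v)\le qa_0$, and *heavy* otherwise. For uniform $a$, a vertex is crossing with probability at most $o(v)/a_0$, and only if $c(v)<2a_0$. So we can fix $a$ with
$$\sum_{v\text{ light}}u(v)\le3p/50.$$
Let $H$ consist of $T$ and the heavy vertices. Heavy vertices have $o(v)\ge(q-2)a_0$, and $\sum_{v\in\Gamma}o(v)\le kp$. Therefore
$$a(|H|+1)\le4kp/q.\tag{4}$$

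*Step 2: extract patches.* Discard $j$ if $Y^j$ touches a light vertex, if $u(s_j)>a$, or if $Y^j$ closes some $v\in H$ with $c(v)\le a$. Since $\sum_ju(s_j)\le rp$, this discards at most $3p/50+p/16+a|H|$ indices.

For each remaining $j$, consider the vertices of $\Gamma$ that are touched by $Y^j$ and have $u\le a$. Let $D_j$ be their component containing $s_j$. Every neighbour $v$ of $D_j$ has $c(v)\le a$, because closing $v$ requires touching its neighbour in $D_j$. If $Y^j$ touches $v$, then $v$ is crossing or lies in $T$. Thus every touched neighbour of $D_j$ lies in $H$ and is open.

If $D_j$ has no open vertex, it is a component of $G-H$. By tameness, this occurs for at most $k^{O(1)}a(|H|+1)$ indices. Discard them too. By (4), at least $p/2$ indices remain.

Keep the patches $(D_j,Y^j|_{D_j})$ of the most frequent demand $\rho'$. While some vertex is a hub of at least one but fewer than $20k^2a$ patches, discard those patches. This loses at most $20k^2a|H|$ indices. By (4), we are left with an $a$-regular family indexed by a set $J'$ of size at least $p/(8k)$.

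By (W3), each $Y^j_{\rho'}$ with $j\in J'$ touches at most $r'=30k^2a$ markers of $J'$. In particular, it is not $\top$.

*Step 3: the excess drops.* Fix $j\in J'$, and write $Y=Y^j_\rho$, $Y'=Y^j_{\rho'}$ and $D=D_j$. Resetting $D$ to untouched in $Y$ is valid and strictly lowers $f$. If $\rho'\le\rho$, an optimal chain for the patch restores $Y$ within width $f(Y)+\rho'$, violating (W2). The cap in $\hat w$ is inactive here, by (W1). Hence $\rho'>\rho$, and $Y\le Y'$.

Let $Z$ attain the minimum in $e(Y')$. By (W1) and (1),
$$e(Y')\le f(Z\vee Y)-f(Z)=f(Y)-f(Z\wedge Y)\le e(Y).$$
Suppose equality holds throughout. Then $Y'=Z\vee Y$ by (W1), and $Z\wedge Y$ attains the minimum in $e(Y)$. Resetting $D$ in $Z\wedge Y$ is valid, so $Z\wedge Y$ has no open vertex in $D$.

Since $D$ is connected and has an open vertex in $Y$, it follows that $Z\wedge Y$ vanishes on $D$. Hence so does $Z$. Thus $Y'$ agrees with $Y$ on $D$ and closes no neighbour of $D$. Resetting $D$ in $Y'$ now violates (W2) at $\rho'$. ∎

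**Lemma 7.** Consider a strip of $G$ with blocks $B_1,\dots,B_m\subseteq\Gamma$ and at most $10k$ apices. Suppose that for each $i$ some configuration $X_i$ with a strong witness closes all blocks before $B_i$ and leaves all blocks after $B_i$ untouched. Then $m\le k^{O(1)}$.

*Proof.* Let $h$ be the most frequent value of $\min(h(B_i),k+1)$, and put $\rho=h-\lambda$. Divide the strip into *segments*, starting a new one at each block with this value. There are at least $m/(k+1)$ segments. Put $\beta=400k^3+2k$.

Call an index $l$ bad for an apex if the apex has a neighbour in one of the segments $l,\dots,l+\beta$, but in at most $\beta$ segments after $l$. Such an $l$ is at most $\beta$ before one of the last $\beta+1$ segments adjacent to that apex. So each apex has at most $(\beta+1)^2$ bad indices.

If $m$ exceeds a suitable polynomial, some $l\ge2$ is bad for no apex and is followed by more than $\beta$ segments. Let $B_j$ start segment $l$. Let $Y$ be entry $\rho$ of the witness of $X_j$.

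By (W4), $Y\ne\top$. A later segment touched by $Y$ has its first block touched or contains an open vertex. So (W4) shows that $Y$ touches at most $\beta$ later segments. In particular, some segment $l'\in(l,l+\beta+1]$ is untouched. Let $M$ be the union of segments $l,\dots,l'-1$. By the choice of $l$, no apex adjacent to $M$ is closed in $Y$.

Replacing $Y|_M$ by $Y|_M\wedge E_j$ therefore gives a configuration above $X_j$. By (1) and (2), it does not increase $f$. So (W1) gives $Y|_M\le E_j$.

Take an optimal chain from $E_{j-1}$ to $E_j$. Its width is $h$, because $h=\lambda+\rho\le f(Y)+\rho\le k$. Meet it with $Y|_M$, and keep $Y$ outside $M$. By (1) and (2), the resulting chain has width at most $f(Y)+\rho$. It ends at $Y$.

Its start $Z$ equals $E_{j-1}$ on $M$, so $f(Z)\le f(Y)$. Also $Z\ne Y$, since $Y$ closes $L_{j-1}$. This violates strong (W2). ∎

**Proposition 8.** Consider maps $x:\Gamma\to\{0,1,2\}$ such that $x$ extends to a configuration with a strong witness, and $2-x$ extends to one with a weak witness. They have at most $k^{O(d^3)}$ distinct open sets of size $d$.

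*Proof.* Otherwise the sunflower lemma gives $k^{cd^2}$ maps $x_j$ whose open sets form a sunflower with core $C$. Here $c$ is as large a constant as we wish. By tameness, some component $\Gamma_0$ of $G[\Gamma\setminus C]$ meets a $k^{-O(1)}$ fraction of the petals. Keep those indices, and choose a marker $s_j\in\Gamma_0$ in each petal.

*Claim.* There is $\Lambda_0=k^{O(d^2)}$ such that, for all $u,v\in\Gamma_0$, fewer than $\Lambda_0$ of the $x_j$ close $u$ and leave $v$ untouched.

Suppose $p\ge\Lambda_0$ maps do, and put $K=G[\Gamma_0]$. Sorting their values at each vertex gives states $y_1\le\dots\le y_p$ of $K$. The open sets of these states are disjoint and nonempty, with total size at most $dp$. Apply Lemma 2(a) to those of size at most $2d$, with $m$ a large polynomial in $k$. We get a strip in $K$ without apices.

For each $i$, choose $u_i\in L_{i-1}$ and $v_i\in L_i$. At least $p/k^{O(d)}$ sorted states close $u_i$ and leave $v_i$ untouched. So the number closing $u_i$ exceeds the number touching $v_i$ by this much. These two numbers are unchanged by sorting. Hence $p/k^{O(d)}$ of the $x_j$ close $u_i$ and leave $v_i$ untouched. Discard the at most $4d$ with an open vertex in $L_{i-1}\cup L_i$, and call the remaining family $J_i$.

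If, for some $i$, every member of $J_i$ has an open vertex in $K-B_i$, repeat with $G[B_i]$, $u_i$, $v_i$ and $J_i$. The number of open vertices of each map in the current graph drops but stays positive. So there are at most $d$ rounds, and a suitable $\Lambda_0=k^{O(d^2)}$ suffices. Only the at most $4d^2$ vertices in the sets $L_{i-1}\cup L_i$ of earlier rounds can have neighbours outside $V(K)\cup T\cup C$. In particular, $V(K)$ stays compact.

In the last round, every $J_i$ has a member with no open vertex in $K-B_i$. By connectivity, it closes all earlier blocks and leaves all later ones untouched. Take a long substrip avoiding the $4d^2$ exceptional vertices. It is a strip of $G$ with apex set $T\cup C$, contradicting Lemma 7. This proves the claim.

Fix $v\in\Gamma_0$. It is open in at most one $x_j$. Suppose at least half of the other maps leave $v$ untouched, and keep those. By the claim, each marker is touched by at most $\Lambda_0$ of them. A digraph of in-degree at most $\Lambda_0$ has an independent set containing a $1/(2\Lambda_0+1)$ fraction of its vertices. So this fraction of the maps can be chosen to touch none of each other's markers, contradicting Lemma 6.

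If instead half of the maps close $v$, apply the same argument to the maps $2-x_j$. ∎

**Effective form.** These proofs are algorithms. Suppose we are given more open sets than Proposition 8 allows, with nondecreasing sequences known only to satisfy (W1). Following the proofs then produces an explicit chain, patch family or strip that violates (W2), (W3) or (W4) for one triple $(X,\rho,Y_\rho)$.

Indeed, the range and the threshold $a$ in Lemma 6 can be found by trying all values. The other steps are counting, greedy selection and minimum cuts. The time is polynomial in $n$ and the size of the given family, apart from evaluating $\hat w(D;L,R)$ on patches and blocks. In each such evaluation, $\Omega=D\setminus(L\cup R)$ is a **proper** subset of $\Gamma$, and $|N(\Omega)|,|L\cup R|\le20k$.

## 5. The algorithm for small tame graphs

A **sweep** is a sequence of states $x_0\le\dots\le x_n$ in which $x_i$ touches exactly $v_1,\dots,v_i$ and has an open set $S_i$ of size at most $4k$. A *partial sweep* may stop before all vertices are touched. Any chain from untouched to closed of width at most $4k$ gives a sweep, and sweeps pass to minors.

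For $I=(a,b]$, let
$$\Gamma_I=\{v:x_a(v)=0,\ x_b(v)=2\}=\{v_{a+1},\dots,v_b\}\setminus S_b.$$
Then $N(\Gamma_I)\subseteq S_a\cup S_b$, and disjoint intervals give nonadjacent sets.

**Proposition 9.** Given a tame graph with $n\le k^{O(k)}$ vertices, a sweep, and disjoint sets $L,R$ with $|L\cup R|\le20k$, we can compute $\hat w(V(G);L,R)$ in time $k^{O(k^{5/3})}$. If it is at most $k$, we also obtain an optimal chain.

*Proof.* Write $\Theta$ for any bound of the form $k^{O(k^{5/3})}$. An **atom** is a component of $G[\Gamma_I\setminus E]$, for an interval $I$ and a set $E$ with $|E|\le t$. There are $n^{O(t)}\le\Theta$ atoms. Each has at most $9k$ neighbours.

We process the atoms $\Gamma$ by increasing size. For each, we compute:

- $\hat w(\Gamma)$, with an optimal chain if it is at most $k$;
- a family $\mathcal S(\Gamma)$ containing all stable sets of size at most $t$, with $k^{O(d^3)}$ members of each size $d$.

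Steps 1–3 concern a set $\Omega$ with $|N(\Omega)|\le20k$ such that all atoms properly contained in $\Omega$ have been processed. Call these *proper atoms*.

*Step 1: candidate open sets.* Take a balanced binary tree of intervals of $(0,n]$. Let $\mathcal L$ consist of $\Omega$ and the components of $G[\Omega\cap\Gamma_I]$ for all tree nodes $I$. Consider any run given by Lemma 3. Let $S$ be its open set just after a step changing a vertex $v$. Every nonempty open set of the run arises in this way.

Call a node *crowded* if its interval contains $v$ or more than $t$ vertices of $S\cup N(\Omega)$. The crowded nodes are determined by $O(k/t)$ minimal ones, so there are $n^{O(k/t)}$ possibilities. Their uncrowded children number $k^{O(1)}$ and cover all vertices except $v$.

For such a child $I=(a,b]$, each component $\Gamma$ of $G[\Omega\cap\Gamma_I]$ is a proper atom, and $S\cap\Gamma\in\mathcal S(\Gamma)$. The other vertices of $S\setminus\{v\}$ lie in the sets $S_b$. By tameness, there are $k^{O(1)}$ such atoms and boundary vertices, and $S$ uses at most $k$ of them. The sizes $d_i\le t$ of the sets $S\cap\Gamma$ satisfy $\sum d_i^3\le kt^2$.

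We can therefore list a family $\mathcal F(\Omega)$, closed under subsets, that contains every open set of every such run. Its size is at most
$$n^{O(k/t)}\,k^{O(k)}\,k^{O(kt^2)}\le\Theta.$$

*Step 2: candidate configurations.* Call the start $X$ of a tail on $\Omega$ *reduced* if no closed free component is a proper atom. For each open set $S$ with $|S|\le k$, we can list $\Theta$ configurations that include all reduced ones.

To do so, split $(0,n]$ into $O(k/t)$ intervals, each with at most $t$ vertices of $S\cup N(\Omega)$. A component of $G[\Omega\setminus S]$ that avoids the sets $S_i$ at their ends is an atom. So only $O(k^2/t)$ components are not proper atoms. Guess their values, and the values on $N(\Omega)$. This forces the values of all components that are not loose.

Next guess $\rho^*$ and, for each open vertex in $S\cup N(\Omega)$, the last $\rho$ for which $U_\rho$ does not close it. These $k^{O(k)}$ guesses determine which proper atoms are free, and those are untouched. By Lemma 5(a), the other loose proper atoms are closed, with $O(k^{3/2})$ exceptions. Guess the exceptions among the $k^{O(1)}$ components.

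*Step 3: computing $\hat w(D;L,R)$ when $\Omega=D\setminus(L\cup R)$ and $|L\cup R|\le20k$.* Fix $b\le k$. View a chain of $G[D]$ of width at most $b$ ending in the final state as a tail on $\Omega$. Steps in $L\cup R$ are ticks. Vertices outside $D$ count as permanently open. The capacity is $b$ minus the number of open vertices in $L\cup R$.

Search backwards from the final state, storing with each state one chain to the end. From a stored state, try lowering each coordinate by one. Keep the result if it is a state above the initial state, has at most $b$ open vertices, and its open set in $\Omega$ belongs to $\mathcal F(\Omega)$. Apply Lemma 5(b) to proper atoms until it is reduced, and then store it.

By Steps 1 and 2, at most $\Theta$ states are stored. We accept if the initial state is stored. This is sound because the chains are explicit.

For completeness, take a chain $P_0,P_1,\dots$ of width at most $b$ given by Lemma 3. We claim that for each $i$ some stored state arises from $P_i$ by resetting vertices of $\Omega$ to $0$. This holds at the end. If $P'$ is such a state for $P_i$, then $P'\wedge P_{i-1}$ equals $P'$ or is one step below it. Its open set is contained in that of $P_{i-1}$, so the search keeps it. Reduction only resets more vertices. The case $i=0$ gives the initial state.

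Thus Step 3 is correct and takes time $\Theta$. In particular, it computes $\hat w(\Gamma)$ for the next atom $\Gamma$.

*Step 4: computing $\mathcal S(\Gamma)$.* A nonempty stable set occurs at a tick of a minimal run. Applying Lemma 3 leaves all ticks unchanged, so assume all open sets of this run lie in $\mathcal F(\Gamma)$. By Lemma 5(c), the configuration $X$ after the tick is reduced. The configuration $X'$ before the tick agrees with $X$ on $\Gamma$. Trying all open sets of size at most $t$ and using Step 2, we list $\Theta$ candidate pairs $(X,X')$.

We can also list $\Theta$ candidates for each witness entry $Y_\rho$ of Lemma 4. Guess the open set of $U_\rho$ from $\mathcal F(\Gamma)$, and guess the values of $U_\rho$ and $Y_\rho$ on $T$. Form $U^\circ$ from these data for $U_\rho$, closing a remaining component exactly when $X$ touches it or it has a closed neighbour in $T$.

For the right guesses, $X\le U^\circ\le U_\rho$. Also $Y_\rho\wedge U^\circ$ has no more open vertices than $Y_\rho$, and the same values on $T$. Hence $Y_\rho$ is the least minimizer in $[X,U^\circ]$ with those values on $T$, and we can compute it. Keep the candidates with $f+\rho\le k$, which all satisfy (W1), and add $\top$. Make the same lists for $2-X'$.

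Now repeat the following.

1. For each pair, find nondecreasing sequences from its lists, starting at $X$ and at $2-X'$. This is reachability in a layered graph. Discard the pair if either sequence does not exist.
2. If, for some $d$, the surviving pairs have more open sets of size $d$ than Proposition 8 allows, run its effective form. Step 3 supplies the values of $\hat w$. Delete the offending entry from its list.

A violation involves only one triple $(X,\rho,Y_\rho)$, so no entry of a true witness is ever deleted. There are at most $\Theta$ deletions. When the process stops, the surviving open sets, together with $\emptyset$, form the required family $\mathcal S(\Gamma)$.

Step 3 only reads stored data about smaller atoms, so the costs do not compound. The total time is $\Theta$. Finally, apply Step 3 with $D=V(G)$. ∎

## 6. Reduction to small tame graphs

A *reduction* either finds a subgraph with $w>k$, or produces a minor $G'$ with fewer vertices such that a chain for $G'$ of width at most $k$ lifts to one for $G$ in polynomial time.

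**Lemma 10.** There is $N=k^{O(k)}$ with the following property. Given a partial sweep of $G$ of length $p\le N$, in time $k^{O(k^{5/3})}$ we can perform a reduction, or conclude that $p<N$ and $K=G[v_1,\dots,v_p]$ is tame. We read only $K$, and delete or contract only vertices closed in $x_p$.

*Proof.* Whenever a computed value of $\hat w$ exceeds $k$ for a set with $L=R=\emptyset$, we stop.

First observe that if $\Gamma_J$ has $k^{O(1)}$ components for every subinterval $J$ of $I$, then $G[\Gamma_I]$ and $G[\{v_i:i\in I\}]$ are tame. Indeed, given $H$, cut $I$ just before and just after each vertex of $H$. Each component left after deleting $H$ meets a set $S_i$ at the end of a piece, or contains a component of $\Gamma_J$ for a piece $J$.

*Case 1: some $\Gamma_I$ has more than $\gamma=(8k+1)^2(16k^2+1)$ components.* Choose a shortest such $I=(a,b]$. It has at most $\gamma+4k+1$ components, since $\Gamma_{(a,b]}\setminus\Gamma_{(a,b-1]}\subseteq S_{b-1}\cup\{v_b\}$. So its components are tame, and Proposition 9 computes their widths.

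Put $H=S_a\cup S_b$. For each subset of $H$ of size at most two, mark the $16k^2+1$ widest components adjacent to all its members, or all of them if there are fewer. Delete an unmarked component $D$.

Take a chain for $G-D$ of width at most $k$. Consider the components marked for the last-opened and first-closed vertices of $N(D)$, or for $\emptyset$ if $N(D)$ is empty. At most $16k$ steps change $H$, and each lies in at most $k$ lifetimes. So one of these components, $D'$, has no such step in its lifetime.

During that lifetime $N(D')$ is open, and therefore so is $N(D)$. At some moment, $D'$ has at least $w(D')\ge w(D)$ open vertices. Remove the steps of $D'$, and at that moment process $D'$ and then $D$ optimally. This lifts the chain.

*Case 2: there is no such interval.* Then $K$ is tame, and we may assume $p=N$. Apply Lemma 2(b) with $m=(8k+2)(8k+5)$, using Proposition 9. This determines $N$. The block vertices outside $L_m$ are closed in $x_p$, so we obtain a strip of $G$.

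Let $h\le k$ be the common value of $w$ on the blocks and their union. Every block has $h(B_i)\ge h$. By Lemma 1, fewer than $8k+2$ have $h(B_i)>h$. Using Proposition 9, find $8k+4$ consecutive blocks with $h(B_i)=h$, and renumber them from $1$.

In $B_{8k+3}$, contract each of the $\lambda$ paths to a vertex and delete the other vertices. Call the result $G'$. Identify the contracted vertices with $R=L_{8k+3}$.

Take a chain for $G'$ of width at most $k$. Apply Lemma 1 to the first $8k+2$ blocks, obtaining $a,b,P$. Reversing the chain if necessary, assume $B_a$ is closed and $B_b$ is untouched in $P$. Every apex is adjacent to both, so it is open in $P$.

Let $M=B_{a+1}\cup\dots\cup B_{8k+3}$ in $G$. Keep the chain outside $M$, and proceed as follows on $M$.

- **Up to $P$.** Give each vertex of $L_a\cup R$ the minimum of its old value and $1$. Leave the rest untouched. Since $B_b$ was untouched, each touched end of an $L_a$–$R$ path was matched in the old chain by its own open vertex between that end and $B_b$.
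- **At $P$.** Process the blocks of $M$ optimally in order, keeping open those vertices of $R$ that are already touched. This costs at most $h$ plus their number. The old state had $h$ open vertices before $B_b$, and one after $B_b$ for each touched vertex of $R$.
- **After $P$.** Keep $M\setminus R$ closed. Give each vertex of $R$ the maximum of its old value and $1$. Since $L_a$ was closed, each path whose end in $R$ was not closed had an open vertex.

The new states are valid, because vertices of $M\setminus(L_a\cup R)$ have only apices as outside neighbours, and these are open at $P$. The width has not increased. ∎

**Proof of Theorem A.** To construct a decomposition, add the vertices one at a time. A chain of width at most $k$ for the previous graph gives a sweep of the new graph, by keeping the new vertex open. Apply Lemma 10 repeatedly to the first $\min(n,N)$ vertices, until we reject or the whole graph is small and tame. Solve it by Proposition 9 and lift the chain. This takes time $k^{O(k^{5/3})}n^{O(1)}$.

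For the linear-time decision algorithm, reject if there are more than $kn$ edges. Otherwise use [14] to reject or obtain a rooted binary tree decomposition with $O(n)$ nodes and bags of size at most $2k$. Process it bottom-up. At each node, we reduce the set $W$ of surviving vertices that occur only strictly below it to size less than $N$.

After the children are processed, $|W|\le2N+4k$. The constructive algorithm rejects or finds a chain of width at most $k$ for $G[W]$. Opening the current bag first and keeping it open gives a partial sweep of the current graph. Apply Lemma 10 until $|W|<N$. The bag is never modified. At the root, solve the remaining graph directly. Each node costs $k^{O(k^{5/3})}$. ∎

**Proof of Corollary B.** We use a standard reduction. Replace each vertex $v$ by a clique $Q_v$ of size $k+1$, and each edge $uv$ by a vertex adjacent to $Q_u\cup Q_v$. We claim the new graph has $w\le2k+1$ exactly when the cutwidth is at most $k$.

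Given an ordering of cutwidth at most $k$, treat each $v$ in turn. Open $Q_v$, close the edges to earlier vertices, open the edges to later vertices, and close $Q_v$.

Conversely, in a chain of width at most $2k+1$, the periods in which the cliques $Q_v$ are entirely open are nonempty and disjoint. Order the vertices by these periods. The vertex for $uv$ is open at some time in each of the periods of $u$ and $v$. So at the start of each period, all edges crossing the preceding cut are open. There are at most $k$ of them. ∎

**Proof of Theorem C.** A minor-minimal graph with $w>k$ has $w\le k+1$, so it has a sweep. If it had more than $N$ vertices, Lemma 10 would give a proper minor with $w>k$. ∎

## References

1. H. Bodlaender, L. Jaffke, J. A. Telle. Typical sequences revisited. arXiv:1905.03643.
2. H. Bodlaender, T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. *J. Algorithms* 21, 1996.
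3. J. Lagergren, S. Arnborg. Finding minimal forbidden minors using a finite congruence. ICALP 1991.
4. M. Fürer. Faster computation of path-width. arXiv:1606.06566.
5. M. Chudnovsky, D. Lokshtanov, E. Nevo. Forbidden subgraphs of graphs with low bandwidth. arXiv:2609.01949.
6. T. Korhonen, D. Lokshtanov. An improved parameterized algorithm for treewidth. STOC 2023.
7. D. Thilikos, M. Serna, H. Bodlaender. Cutwidth I: a linear time fixed parameter algorithm. *J. Algorithms* 56, 2005.
8. J. Lagergren. Upper bounds on the size of obstructions and intertwines. *J. Combin. Theory B* 73, 1998.
9. H. Tamaki. A polynomial time algorithm for bounded directed pathwidth. WG 2011.
10. H. Nagamochi. Linear layouts in submodular systems. ISAAC 2012.
11. C. Jin, M. Purohit, Z. Svitkina, E. Vee, J. Wang. New tools for peak memory scheduling. arXiv:2312.13526.
12. A. Giannopoulou, M. Pilipczuk, J.-F. Raymond, D. Thilikos, M. Wrochna. Cutwidth: obstructions and algorithmic aspects. *Algorithmica* 81, 2019.
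13. P. Erdős, R. Rado. Intersection theorems for systems of sets. *J. London Math. Soc.* 35, 1960.
14. T. Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.
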